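\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[subsection]{Remark}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\gt}{\tilde{\mathfrak g}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\st}{\mathfrak s}
\newcommand{\OO}{\mathcal O}
\newcommand{\WW}{\mathcal W}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cond}{cond}

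\title[Incomplete exponential sums on classical groups]{Incomplete exponential sums on classical groups and Manin's conjecture for hypersurfaces in Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Weyl inequality for incomplete hypergeometric exponential sums over $\mathbb F_q(t)$. The sums run over points of given height on the Grassmannians which compactify the classical groups, and the exponent saved tends to infinity with the rank. As an application, we prove Manin's conjecture, with Peyre's constant and a power saving, for every smooth hypersurface of degree $d$ defined over $\mathbb F_q$ in an ordinary, Lagrangian or orthogonal Grassmannian of rank $\gg d^6$, when $q$ is large and the characteristic exceeds $40d$. It follows that the spaces of rational curves of large degree on these hypersurfaces are irreducible of the expected dimension.

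\noindent\textbf{Key words:} exponential sum, circle method, quasi-map, Manin's conjecture.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be a finite field of cardinality $q$ and characteristic $p$, and fix a nontrivial character $\psi:k\to\mathbb C^*$. A Laurent polynomial on a reductive group is a function $g\mapsto\sum_j\Tr(A_j\rho_j(g))$, where the $\rho_j$ are representations. When it is nondegenerate, the hypergeometric sum
\[\sum_{g}\psi\Big(\sum_j\Tr(A_j\rho_j(g))\Big)\]
over the $k$-points of the group has square root cancellation. This is proved $\ell$-adically in \cite{FL} and $p$-adically in \cite{LL,FLL}, extending the case of tori \cite{AS,DL}.

Such complete sums control the zeros of a Laurent polynomial modulo a prime. To count its zeros over the global field $k(t)$, one needs \emph{incomplete} sums, in which $g$ runs over the $k(t)$-points of a given height. We estimate these sums for the classical groups of large rank, strongly enough to carry out the circle method.

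\subsection{Basic setting}\label{setting}
All fields have characteristic different from $2$. Let $E$ be a vector space of dimension $n$, and let $r\geq3$. We consider three types of varieties $X$ of $r$-dimensional subspaces of $E$:
\begin{itemize}
\item[(A)] $n\geq 2r$, $G=\mathrm{SL}(E)$, and $X$ is the Grassmannian;
\item[(C)] $n=2r$, $G=\mathrm{Sp}(E)$, and $X$ is the Lagrangian Grassmannian;
\item[(D)] $n=2r$, $G=\mathrm{Spin}(E)$ is split, and $X$ is one component of the variety of maximal isotropic subspaces.
\end{itemize}
Embed $X$ in $\PP(V)$, where $V=\bigwedge^rE$ in types A and C, and $V$ is a half-spin representation in type D. Let $\mathcal S$ be the tautological subbundle on $X$. Define $D=\dim X$, $\omega_X=\OO(-\iota)$ and $\det\mathcal S=\OO(-\epsilon)$. The values are
\[\begin{array}{c|ccc}
 & D&\iota&\epsilon\\ \hline
\text{A}& r(n-r)&n&1\\
\text{C}& r(r+1)/2&r+1&1\\
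\text{D}& r(r-1)/2&2r-2&2
\end{array}\]
In each case $\iota>r$ and $n\leq2\iota$. A constant is said to depend on $X$ if it depends only on the type, $r$ and $n$.

Let $\hat X\subset V$ be the cone over $X$. It is cut out by quadrics. A point $y\in\hat X-\{0\}$ determines a subspace $S_y\subset E$, whose Pl\"ucker vector is a homogeneous polynomial of degree $\epsilon$ in $y$.

Fix $v_0\in\hat X-\{0\}$ and a complement $S'$ of $S_{v_0}$, isotropic in types C and D. The subspaces transversal to $S'$ form the \emph{big cell} of $X$. They are the graphs of the elements of a vector group $\mm\subset G$, consisting of rectangular, symmetric or alternating matrices. For $M\in\mm$, put $\sigma(M)=\exp(M)v_0$. Up to sign, its coordinates are the minors of $M$ in types A and C, and the principal Pfaffians in type D. Write $y_0$ for the coordinate of $y\in V$ along $v_0$. Every $y\in\hat X$ with $y_0\neq0$ equals $y_0\sigma(M)$ for a unique $M$.

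Let $f$ be a form of degree $d\geq1$ on $V$. We say that $f$ is \emph{smooth on $X$} if the scheme $Y=X\cap\{f=0\}$ is smooth of dimension $D-1$.

\subsection{Incomplete hypergeometric sums}
Identify $H_e=H^0(\PP^1,\OO(e))$ with the polynomials in $t$ of degree $\leq e$. Let $A_e\subset V\otimes H_e$ be the reduced closed subscheme of those $x$ which take values in $\hat X$. It is the cone over Drinfeld's space of quasi-maps. The open subset $A_e^\circ$ of those $x$ with no zero on $\PP^1$ is a $\mathbb G_m$-torsor over the scheme $\Mor_e(X)$ of morphisms $\PP^1\to X$ of degree $e$. Note that $\Mor_e(X)(k)$ is the set of points of $X(k(t))$ of height $q^e$. For a linear form $\alpha\in H_{de}^\vee$, define
\[\Hyp_e(\alpha)=\sum_{x\in A_e^\circ(k)}\psi\big(\alpha(f(x))\big).\]

A nonzero $g\in H_m$ \emph{kills} $\alpha\in H_N^\vee$ if $\alpha(gH_{N-m})=0$. As in \cite{Sa}, let $\deg\alpha$ be the least $m$ for which such a $g$ exists. It plays the role of the size of the denominator in Weyl's inequality. It is unchanged by field extension, and a dimension count gives $\deg\alpha\leq N/2+1$.

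Taking graphs embeds $\mathrm{GL}_r$, $\mathrm{Sp}_r$ ($r$ even) and $\mathrm{SO}_r$ as dense open subsets of the varieties $X$ with $n=2r$, and $f$ restricts to a Laurent polynomial. For $\mathrm{GL}_r$, for instance, we have $f(\sigma(g))=\sum_j\Tr(A_j\rho_j(g))$, where the $\rho_j$ are the tensor products of $d$ exterior powers. Up to boundary terms, $\Hyp_0$ is then a hypergeometric sum on $\mathrm{GL}_r\times\mathbb G_m$. Its nondegeneracy in the sense of \cite{LL} requires $f$ to have no critical point on any two-sided orbit in $\hat X-\{0\}$, and so implies that $f$ is smooth on $X$.

Our main results are as follows.

\begin{thm}\label{weyl}
Let $\lambda\geq1$ be an integer, and suppose $r\geq2^{32}\lambda^4d^6$. There is a constant $C$, depending only on $X$, $d$ and $\lambda$, with the following property. If $p>8\lambda d$ and $f$ is smooth on $X$, then for all $e\geq0$ and all $\alpha\in H_{de}^\vee$,
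\[|\Hyp_e(\alpha)|\leq C^{e+1}q^{\iota e-\frac\lambda2\deg\alpha+C}.\]
\end{thm}

The trivial bound is of order $q^{\iota e+D+1}$. For a closed point $v$ of $\PP^1$, let $k_v$ be its residue field and $q_v=\#k_v$. For $T=X$ or $T=Y$, Peyre's constant \cite{Pe} takes the form
\[c(T)=\frac{q^{\dim T+1}}{q-1}\prod_v\Big(1-\frac1{q_v}\Big)\frac{\#T(k_v)}{q_v^{\dim T}}.\]

\begin{thm}\label{manin}
Suppose $r\geq2^{42}d^6$. There are positive constants $q_0,\eta,C$, depending only on $X$ and $d$, with the following property. If $p>40d$, $q\geq q_0$, and $Y\subset X$ is a smooth hypersurface of degree $d$ over $k$, then for all $e\geq1$,
\[\big|\#\Mor_e(Y)(k)-c(Y)\,q^{(\iota-d)e}\big|\leq q^{(\iota-d-\eta)e+C}.\]
\end{thm}

Since $\omega_Y=\OO(d-\iota)$, this is Manin's conjecture for $Y$ over $k(t)$, with empty exceptional set.

\begin{cor}\label{irred}
Suppose $r\geq2^{42}d^6$. There is a constant $e_0$, depending only on $X$ and $d$, with the following property. Let $Y\subset X$ be a smooth hypersurface of degree $d$ over a field of characteristic $0$ or $>40d$. For $e\geq e_0$, the scheme $\Mor_e(Y)$ is a geometrically irreducible local complete intersection of dimension $(\iota-d)e+D-1$.
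\end{cor}

\begin{rmk}
We have not tried to optimize the bound on $r$. Some such bound is necessary, and a large index does not replace it. In type A with $3\leq r\leq d$, take a linear space $\Pi\subset X$ of dimension $n-r<D/2$. By Bertini's theorem, a general $Y\supset\Pi$ is smooth. But $\dim\Mor_e(\Pi)>(n-r+1)e$, so the conclusions of \ref{manin} and \ref{irred} fail for $Y$, however large $n$ is.
\end{rmk}

\subsection{Earlier work}
Manin's conjecture for $X$ itself is proved in \cite{FMT}, and in \cite{Pe} over function fields. For smooth hypersurfaces in projective space, the function field circle method is developed in \cite{Lee,BV}. Following an idea of Pugin, Sawin \cite{Sa} treats a minor arc sum for a Fermat hypersurface as a complete sum in many variables, and bounds it through the dimension of its critical locus. Hase-Liu \cite{HL} extends this to smooth forms in quadratically many variables. We adopt this strategy. In Grassmannians, Findley \cite{Fi} proves irreducibility of spaces of rational curves on general hypersurfaces of low degree.

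These versions of the circle method sum over vector spaces, and they do not reach our situation. In type A with $n=2r$, the pullback of $f$ to $n\times r$ matrices has degree $rd$ and is singular in codimension at most $2r+4$. In types C and D one must moreover impose about $r^2/2$ quadratic equations. We work instead on the singular variety $A_e$. The main new step is a bound for the critical locus there. We obtain it by forcing base points, in the spirit of bend-and-break \cite{Mo}, and by using a moment map to restrict the directions in which a critical curve can break.

In Section \ref{crit} we define the critical locus. Section \ref{break} studies how a family of quasi-maps acquires base points, and Section \ref{dimension} uses this to bound the dimension of the critical locus. Theorem \ref{weyl} is proved in Section \ref{estimate}, and the applications in Section \ref{application}. The appendix contains the equidistribution statement needed on the major arcs.

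\section{Critical loci}\label{crit}

In Sections \ref{crit}--\ref{dimension}, $k$ is an algebraically closed field in which $2d\neq0$, and $f$ is smooth on $X$.

\subsection{}\label{strata}
Since $T_X$ is globally generated, $\Mor_e(X)$ is smooth of pure dimension $\iota e+D$. A nonzero $x\in A_e$ can be written as $hx^\circ$ with $h\in H_i$ and $x^\circ\in A^\circ_{e-i}$, uniquely up to a scalar. Those $x$ with a given $i$ form a set of dimension $\iota e+D+1-(\iota-1)i$. Hence $\dim A_e=\iota e+D+1$. For $B\subset A_e$ we write $\codim B=\dim A_e-\dim B$.

For $\alpha\in H_N^\vee$ and $0\neq w\in H_c$ with $c\leq N$, let $\alpha w\in H_{N-c}^\vee$ be the form $g\mapsto\alpha(wg)$. Clearly $\deg(\alpha w)\geq\deg\alpha-c$.

\begin{lem}\label{degree}
Let $\alpha\in H_N^\vee$.
\begin{enumerate}
\item If $g\in H_m$ and $g'\in H_{m'}$ kill $\alpha$, and $m+m'\leq N+1$, then $\gcd(g,g')$ kills $\alpha$.
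\item Let $u_1,\dots,u_j$ be algebraically independent over a field of definition of $\alpha$. Let $w=\prod(t-u_i)^{c_i}$, where $0\leq c_i\leq c$ and $N'=N-\sum c_i\geq0$. Then
\[\deg(\alpha w)\geq\min\{\deg\alpha,(N'-c)/2\}.\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let the gcd have degree $l$. The Koszul complex and the vanishing of $H^1(\PP^1,\OO(N-m-m'+l))$ give $gH_{N-m}+g'H_{N-m'}=\gcd(g,g')H_{N-l}$.

(2) By induction we may take $j=1$. Let $g$ and $g'$, of minimal degrees $m$ and $m'$, kill $\alpha$ and $\alpha w$ respectively. Choose $g$ over the field of definition of $\alpha$, so that it is prime to $w$. Both $g$ and $g'w$ kill $\alpha$. If $m'<m$, their gcd has degree $<m$, so (1) gives $m+m'+c_1\geq N+2$. As $m\leq N/2+1$, we get $m'\geq N/2-c_1=(N'-c_1)/2$.
\end{proof}

\subsection{The moment map}\label{moment}
Let $\g$ be the Lie algebra of $G$. Put $\gt=\mathfrak{gl}(E)$ in type A, and $\gt=\g$ otherwise. Then $\gt$ acts on $V$, and the trace form of $E$ is nondegenerate on $\gt$. For $y\in\hat X-\{0\}$ we have $\gt y=\g y=T_y\hat X$, and
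\[\st_y:=\{\xi\in\g:\xi y=0\}=\{\xi\in\g:\xi S_y\subset S_y,\ \Tr(\xi|S_y)=0\}.\]
The orthogonal of $\st_y$ in $\gt$ consists of those $\mu$ which preserve $S_y$ and induce scalars on both $S_y$ and $E/S_y$. We call such $\mu$ \emph{adapted} to $S_y$. In types C and D the two scalars are opposite. The set
\[\mathcal N=\{(y,\mu)\in\hat X\times\gt: y=0\text{ or $\mu$ is adapted to }S_y\}\]
is closed. We say that a polynomial $P\in\gt[t]$ is \emph{adapted} to $x\in A_e$ if $(x(u),P(u))\in\mathcal N$ for all $u\in\A^1$. It suffices to check this for all but finitely many $u$. So for $h\neq0$, $P$ is adapted to $hx$ if and only if it is adapted to $x$.

Define $\Phi:\hat X\to\gt$ by
\[\Tr(\Phi(y)\xi)=\dd f_y(\xi y)\qquad(\xi\in\gt).\]
Suppose $y\neq0$ and $\Phi(y)=0$. Then $\dd f_y$ vanishes on $T_y\hat X$, and $f(y)=0$ by Euler's formula. This contradicts the smoothness of $Y$. Thus $\Phi^{-1}(0)=\{0\}$. Since $\Phi$ is homogeneous, it is a finite morphism.

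For $1\leq\kappa\leq r$, let
\[\WW_\kappa=\{\mu\in\gt:\rank(\mu-c)<\kappa\text{ for some scalar }c\}.\]
This is a closed cone of dimension $\leq2\kappa n$. Therefore
\begin{equation}\label{lowrank}
\dim\Phi^{-1}(\WW_\kappa)\leq 2\kappa n\leq4\kappa\iota.
\end{equation}

\subsection{}
For $\alpha\in H_{de}^\vee$, let $f_\alpha$ be the function $x\mapsto\alpha(f(x))$ on $A_e$. Its \emph{critical locus} $\Sigma_\alpha$ is the set of $x\in A_e$ such that
\begin{equation}\label{critical}
\alpha\Big(\frac{\dd f_x(\xi x)}{t-u}\Big)=0\quad\text{whenever }u\in\A^1,\ x(u)\neq0,\ \xi\in\st_{x(u)}.
\end{equation}
Here $\dd f_x(\xi x)$ is a polynomial in $t$ which vanishes at $u$.

\begin{lem}\label{closed}
The set $\Sigma_\alpha$ is a closed cone, and $\dim\Sigma_\alpha$ is upper semicontinuous in $\alpha$. For $0\neq h\in H_b$ and $x\in A_{e-b}$, we have $hx\in\Sigma_\alpha$ if and only if $x\in\Sigma_{\alpha h^d}$.
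\end{lem}

\begin{proof}
Applying $\alpha$ in the variable $t$, put
\[\mu_{\alpha,x}(u)=\alpha\Big(\frac{\Phi(x(t))-\Phi(x(u))}{t-u}\Big)\in\gt.\]
This is polynomial in $(\alpha,x,u)$, and the left side of \eqref{critical} is $\Tr(\mu_{\alpha,x}(u)\xi)$. Hence $x\in\Sigma_\alpha$ if and only if $\mu_{\alpha,x}$ is adapted to $x$. This condition is closed in $(\alpha,x)$ and invariant under scaling $x$. Projectivizing in $x$ gives the semicontinuity. We also see that \eqref{critical} need only be checked for all but finitely many $u$. The last assertion now follows from $\dd f_{hx}(\xi hx)=h^d\,\dd f_x(\xi x)$.
\end{proof}

Although $A_e$ is singular, the tangent vectors in \eqref{critical} can be integrated.

\begin{lem}\label{flow}
Let $x\in A_e-\Sigma_\alpha$. There are an open neighborhood $U$ of $x$ and a morphism $a:\A^1\times U\to A_e$ such that $a(0,\cdot)$ is the inclusion and $\partial_sf_\alpha(a(s,x))|_{s=0}\neq0$.
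\end{lem}

\begin{proof}
Choose $u$ for which \eqref{critical} fails, and take $v_0=x(u)$. Each complement $S'$ as in \ref{setting} gives a Levi subgroup of the stabilizer of $S_{v_0}$. We claim that the root vectors of these Levi subgroups, with respect to all their maximal tori, span $\st_{v_0}$. Indeed, $\st_{v_0}=\mathfrak l'\oplus\mathfrak u$, where $\mathfrak u$ is the abelian nilradical and $\mathfrak l'$ is $\mathfrak{sl}_r\times\mathfrak{sl}_{n-r}$ or $\mathfrak{sl}_r$. Nilpotent matrices of rank one span each factor of $\mathfrak l'$. Conjugating by $\exp(\nu)$ with $\nu\in\mathfrak u$ replaces $\xi\in\mathfrak l'$ by $\xi+[\nu,\xi]$, and $[\mathfrak u,\mathfrak l']=\mathfrak u$. This proves the claim.

We can thus choose $S'$ and a root subgroup $\zeta:\mathbb G_a\to G$ of the corresponding Levi subgroup such that \eqref{critical} fails for $\xi=\zeta'(0)$. This subgroup fixes $v_0$ and normalizes $\mm$. Let $U=\{y\in A_e:y_0(u)\neq0\}$. Write $y\in U$ as $y_0\sigma(M)$, where $M\in\mm(k(t))$ is regular at $u$. Put $\zeta_s=\zeta(s/(t-u))$, and let $R_s\in\mm\otimes(t-u)^{-1}k[(t-u)^{-1}]$ be the polar part of $\Ad(\zeta_s)M$ at $u$. The coefficients of $R_s$ are regular functions of $(s,y)\in\A^1\times U$. Define
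\[a(s,y)=\exp(-R_s)\,\zeta_s\,y=y_0\,\sigma\big(\Ad(\zeta_s)M-R_s\big).\]
By the first expression, this is a section of $V\otimes\OO(e)$ over $\PP^1-\{u\}$ with values in $\hat X$. By the second, it is regular at $u$. As $\A^1\times U$ is reduced, we get a morphism to $A_e$, and $a(0,y)=y$.

For $y=x$ we have $M(u)=0$, so $R_s\equiv0\bmod s^2$. Hence $a(s,x)\equiv x+s\,\xi x/(t-u)\bmod s^2$, and the derivative in question is the left side of \eqref{critical}.
\end{proof}

\section{Base points in families of quasi-maps}\label{break}

\subsection{}\label{gamma}
For $S\in X$ and $b\geq1$, let
\[\Gamma_b(S)=\{S'\in X:\dim (S\cap S')\geq r-\epsilon b\},\qquad\gamma(b)=\iota b-1-\dim\Gamma_b(S).\]
For the relation between these Schubert varieties and curves of degree $b$, see \cite{BKT}. Put $r_0=\lfloor r/\epsilon\rfloor$. If $b\geq r_0$, then $\Gamma_b(S)=X$. If $b\leq r_0$, then $\Gamma_b(S)$ is the closure of the set of matrices of rank $\leq\epsilon b$ in a big cell centered at $S$. In types A, C, D respectively, its dimension is then $b(n-b)$, $br-b(b-1)/2$, $b(2r-2b-1)$, and so
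\[\gamma(b)=b^2-1,\qquad b(b+1)/2-1,\qquad 2b^2-b-1.\]
It follows that $\gamma(b)\geq b(\min\{b,r_0\}-1)/2$ for all $b$. For any integer $0\leq\beta<r_0$, we therefore have
\begin{equation}\label{gain}
\gamma(b)\geq0,\qquad\gamma(b)\geq\iota b-D-1,\qquad\gamma(b)\geq\beta b/2\ \text{ if }b>\beta.
\end{equation}
These formulas also hold for $r<3$, provided that $X$ is not a point.

\begin{lem}\label{limit}
Let $u\in\A^1$ and $x\in A_e(k[[\varpi]])$, with $x(u)\neq0$. Suppose $x\equiv(t-u)^bx'\bmod\varpi$, where $b\geq1$ and $x'(u)\neq0$. Then the limit $S$ of $S_{x(u)}$ as $\varpi\to0$ lies in $\Gamma_b(S_{x'(u)})$.
\end{lem}

\begin{proof}
Let $R$ be the localization of $k[[\varpi]][t]$ at $(\varpi,t-u)$. It is regular of dimension $2$. Let $\omega\in\bigwedge^rE\otimes R$ be the Pl\"ucker vector of $x$. Modulo $\varpi$, it vanishes to order exactly $\epsilon b$ at $u$. The module $\{v\in E\otimes R:v\wedge\omega=0\}$ is a second syzygy of rank $r$, so it has a basis $v_1,\dots,v_r$. The quotient of $E\otimes R$ by it is torsion free. Hence the coordinates of $v_1\wedge\dots\wedge v_r$ have no common factor, and $\omega\in R\cdot v_1\wedge\dots\wedge v_r$.

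So $v_1\wedge\dots\wedge v_r\bmod\varpi$ vanishes to order $\leq\epsilon b$ at $u$. The values of the $v_i$ at the closed point therefore span a subspace $I$ of dimension $\geq r-\epsilon b$. Reduce the relation $v_i\wedge\omega=0$ modulo $\varpi$ and divide by $(t-u)^{\epsilon b}$. This gives $I\subset S_{x'(u)}$. Reducing instead modulo $t-u$ and dividing by a power of $\varpi$ gives $I\subset S$.
\end{proof}

The next proposition says that a base point can be imposed without increasing the codimension. The codimension drops if the base point is multiple, or if the family carries an adapted polynomial of large rank.

\begin{prop}\label{breaking}
Let $B\subset A_e$ be an irreducible closed cone with $\codim B<\iota e$, and let $u\in\A^1$. There are an integer $1\leq b\leq e$ and a nonzero irreducible closed cone $B'\subset A_{e-b}$, with $(t-u)^bB'\subset B$, such that $\Delta=\codim B-\codim B'$ has the following properties.
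\begin{enumerate}
\item $\Delta\geq\gamma(b)$.
\item Let $x\mapsto P_x$ be a morphism $B\to\gt\otimes H_N$ such that $P_x$ is adapted to $x$, and let $1\leq\kappa\leq r$. If $P_x(u)\notin\WW_\kappa$ for some $x\in(t-u)^bB'$, then $\Delta\geq\kappa b$.
\end{enumerate}
\end{prop}

\begin{proof}
If $x(u)=0$ on all of $B$, write $B=(t-u)B'$. Then $\Delta=\iota$, and both assertions hold.

Otherwise, let $B_u$ be the fiber over $0$ of the map $B\to\hat X$, $x\mapsto x(u)$. It contains $0$, and its components are cones of dimension $\geq\dim B-D-1>0$. Write one of them as $(t-u)^bB'$, with $x'(u)\neq0$ for general $x'\in B'$.

Let $\tilde B\subset B\times X$ be the closure of the graph of $x\mapsto S_{x(u)}$. It is the blow-up of $B$ along $B_u$, so the preimage of $B_u$ has pure dimension $\dim B-1$. One of its components maps onto $(t-u)^bB'$. Let $\Lambda\subset X$ be the fiber of $\tilde B$ over a general point $x=(t-u)^bx'$ of $(t-u)^bB'$. Then $\dim B-1\leq\dim B'+\dim\Lambda$, that is,
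\[\Delta\geq\iota b-1-\dim\Lambda.\]
Every point of $\tilde B$ is a limit of points of the graph along a formal arc. So Lemma \ref{limit} gives $\Lambda\subset\Gamma_b(S_{x'(u)})$, which proves (1).

In (2), the element $\mu=P_x(u)$ lies outside $\WW_\kappa$, since $x$ is general. It is adapted to $S_{x'(u)}$, because $P_x$ is adapted to $x'$. By continuity on $\tilde B$, it is also adapted to every $S\in\Lambda$. If $\mu$ has two distinct eigenvalues, each such $S$ is an eigenspace. Then $\Lambda$ is finite and $\Delta\geq\iota b-1\geq\kappa b$.

If $\mu$ has one eigenvalue $c$, then $\nu=\mu-c$ has square zero and rank $\kappa'\geq\kappa$. In types C and D we have $c=0$ and $\ker\nu=(\operatorname{im}\nu)^\perp$. The subspaces to which $\mu$ is adapted form the variety
\[X_\nu=\{S\in X:\operatorname{im}\nu\subset S\subset\ker\nu\}.\]
If $X_\nu$ is a point, we conclude as before. If not, it has the same type as $X$, with $(r,n)$ replaced by $(r-\kappa',n-2\kappa')$. Its index is thus $\leq\iota-\kappa$. The inequality $\gamma(b)\geq0$ for $X_\nu$ gives
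\[\dim\Lambda\leq\dim\big(X_\nu\cap\Gamma_b(S_{x'(u)})\big)\leq(\iota-\kappa)b-1.\qedhere\]
\end{proof}

\subsection{}\label{iterate}
Given $B_0\subset A_e$ and distinct points $u_1,u_2,\dots$, we may apply the proposition repeatedly. We call this \emph{breaking} $B_0$ at the $u_i$. After $j$ steps we have integers $b_i\geq1$ and $\Delta_i\geq0$, and a cone $B_j\subset A_{e_j}$, such that
\[e_j=e-\sum_{i\leq j}b_i,\qquad h_jB_j\subset B_0,\qquad\codim B_j+\sum_{i\leq j}\Delta_i=\codim B_0,\]
where $h_j=\prod_{i\leq j}(t-u_i)^{b_i}$. A further step is possible whenever $\codim B_0<\iota e_j$.

\begin{lem}\label{few}
Let $P\in\gt[t]$ have degree $<m$ and be adapted to a nonzero $x\in A_e$. Suppose $2\kappa\leq r$. If $P(u)\in\WW_\kappa$ for $2m$ distinct points $u$, then $P(u)\in\WW_{2\kappa}$ for all $u$.
\end{lem}

\begin{proof}
Let $\varphi:\PP^1\to X$ be the morphism defined by $x$. For every $u\in\A^1$, $P(u)$ is adapted to $\varphi(u)$. The two scalars $c_1(u),c_2(u)$ are polynomials in $u$. They have degree $<m$, being eigenvalues of $P$. If $c_1(u)\neq c_2(u)$, then $P(u)-c$ has rank $\geq r$ for all $c$. So $c_1-c_2$ vanishes at the given points, and hence identically.

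Now $P-c_1$ is nilpotent, so it has rank $<\kappa$ at the given points. Each of its minors of size $2\kappa$ has degree $<2\kappa m$, and vanishes to order $\geq\kappa$ at $2m$ points. These minors are therefore zero.
\end{proof}

\section{Dimension of the critical locus}\label{dimension}

We first treat a general $\alpha$, by specializing it to a sum of evaluations. We then reduce an arbitrary $\alpha$ to a general one.

\begin{lem}\label{interpolate}
Let $W\subset X$ be closed of dimension $\leq w$. Let $Z\subset\A^1$ consist of $m\geq1$ points, and suppose $16e\leq rm$. Then $\{\varphi:\varphi(Z)\subset W\}$ has codimension at least
\[\min\{\iota e/4-wm,\ re/4-r^2\}\]
in $\Mor_e(X)$.
\end{lem}

\begin{proof}
Write $\varphi^*\mathcal S^\vee=\bigoplus_{i=1}^r\OO(s_i)$. Then $s_i\geq0$ and $\sum s_i=\epsilon e$. Put $s=\sum_i\min\{s_i,m/2\}$.

First consider those $\varphi$ with $s\geq\epsilon e/2$. Write $\varphi^*T_X=\bigoplus\OO(a_j)$. According to the type, $T_X$ is $\mathcal S^\vee\otimes(E/\mathcal S)$, $\mathrm{Sym}^2\mathcal S^\vee$ or $\bigwedge^2\mathcal S^\vee$. So $\sum_j\min\{a_j,m\}$ is at least $(n-r)s$, $(r+1)s$ or $(r-1)s$, and in each case at least $\iota e/4$. Hence
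\[h^0(\varphi^*T_X(-Z))\leq\sum_j\big(a_j+1-\min\{a_j,m\}\big)\leq\iota e+D-\iota e/4.\]
This bounds the dimension at $\varphi$ of the fiber of the evaluation map $\Mor_e(X)\to X^m$. As $\dim W^m\leq wm$, we get the first term of the minimum.

Now suppose $s<\epsilon e/2$, and let $I=\{i:s_i>m/2\}$. Then $\sum_{i\notin I}s_i<\epsilon e/2<\sum_{i\in I}s_i$, and $\#I\leq2\epsilon e/m\leq r/4$. Hence
\[h^1(\End\varphi^*\mathcal S)\geq\sum_{i\in I,\,j\notin I}(s_i-s_j-1)\geq(r-2\#I)\frac{\epsilon e}2-r^2\geq\frac{re}4-r^2.\]
In the stack of vector bundles on $\PP^1$, the locus of a given bundle $\mathcal E$ has codimension $h^1(\End\mathcal E)$. It remains to see that $\varphi\mapsto\varphi^*\mathcal S$ is a smooth morphism to this stack. Let $\mathcal P$ be the kernel of $\g\otimes\OO_X\to T_X$. The Kodaira--Spencer map is the composite
\[H^0(\varphi^*T_X)\to H^1(\varphi^*\mathcal P)\to H^1(\End\varphi^*\mathcal S).\]
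The first arrow is onto because $H^1(\PP^1,\OO)=0$. The second is onto because $\mathcal P\to\End\mathcal S$ is onto.
\end{proof}

\begin{prop}\label{general}
Let $K\geq1$ be an integer with $r\geq2^{16}K^2$. For every $e$, we have $\codim\Sigma_\alpha\geq Ke-r^2$ for all $\alpha$ in a dense open subset of $H_{de}^\vee$.
\end{prop}

\begin{proof}
By Lemma \ref{closed}, it is enough to find one such $\alpha$. We may assume $e\geq2^{11}K$, since otherwise $Ke<r^2$. Put
\[\kappa=8K,\qquad m=\Big\lfloor\frac e{2^{10}K}\Big\rfloor\geq\frac e{2^{11}K}.\]
Choose a set $Z$ of $m$ points of $\A^1$, and let $\alpha(g)=\sum_{z\in Z}g(z)$. For $u\notin Z$ with $x(u)\neq 0$, condition \eqref{critical} says that $\sum_z\Phi(x(z))/(z-u)$ is adapted to $S_{x(u)}$. So for $x\in\Sigma_\alpha$, the polynomial
\[P_x(t)=\sum_{z\in Z}\Phi(x(z))\prod_{z'\in Z-\{z\}}(t-z')\]
is adapted to $x$. It has degree $<m$.

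Let $B_0$ be a component of $\Sigma_\alpha$. We may assume $\codim B_0\leq Ke$. Break $B_0$ at points $u_i\notin Z$. Call step $i$ \emph{bad} if $P_x(u_i)\in\WW_\kappa$ for all $x\in h_iB_i$. If step $i$ is not bad, then $\Delta_i\geq8Kb_i$, by Proposition \ref{breaking}(2) applied to $x\mapsto P_{h_{i-1}x}$. If $b_i>16K$, the same inequality holds by \eqref{gain}. As $\sum\Delta_i\leq Ke$, the steps of these two kinds lower the degree by at most $e/8$ in total.

As long as at most $2m$ steps are bad, the remaining steps lower the degree by at most $32Km\leq e/32$. Then $e_j\geq3e/4$, so $\iota e_j>Ke$ and we can continue. Since each step lowers the degree, we reach a stage $j$ with exactly $2m$ bad steps and $e_j\geq3e/4$.

The sets $h_iB_i$ are decreasing. By Lemma \ref{few}, we thus have $P_x(z)\in\WW_{2\kappa}$ for all $x\in h_jB_j$ and $z\in Z$. But $P_x(z)$ is a nonzero multiple of $\Phi(x(z))$, and $h_j(z)\neq0$. Hence
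\[x(z)\in\Phi^{-1}(\WW_{2\kappa})\qquad\text{for all }x\in B_j,\ z\in Z.\]
Let $W\subset X$ be the projectivization of $\Phi^{-1}(\WW_{2\kappa})$. By \eqref{lowrank}, $\dim W\leq64K\iota$.

Write a general $x\in B_j$ as $hx^\circ$ with $h\in H_i$, as in \ref{strata}. If $i\geq m/2$, then
\[\codim B_j\geq(\iota-1)m/2\geq re/(2^{12}K)\geq Ke.\]
If $i<m/2$, then $x^\circ$ defines a morphism of degree $e'\in[e/2,e]$ which sends some $m'=\lceil m/2\rceil$ points of $Z$ into $W$. We have $16e'\leq rm'$ and $64K\iota m'\leq\iota e/16$. Lemma \ref{interpolate} gives
\[\codim B_j\geq\min\{\iota e/16,\ re/8-r^2\}\geq Ke-r^2.\]
Since $\codim B_0\geq\codim B_j$, we are done in both cases.
\end{proof}

\begin{thm}\label{codim}
Let $\lambda\geq1$ be an integer. Suppose that $r\geq2^{32}\lambda^4d^6$ and that $k$ has characteristic $p>8\lambda d$. There is a constant $C$, depending only on $X$, $d$ and $\lambda$, such that for all $e$ and all $\alpha\in H_{de}^\vee$,
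\[\codim\Sigma_\alpha\geq\lambda\deg\alpha-C.\]
\end{thm}

\begin{proof}
Put $m=\deg\alpha$. We may assume that $m$ is large in terms of $X$, $d$ and $\lambda$. In particular $m\leq de/2+1$ gives $m\leq de$. Set
\[K=2^8\lambda^2d^3,\qquad\beta=8\lambda d,\qquad e^*=\frac m{2^7\lambda d^3}\leq\frac e{2^7}.\]
Denote the given field by $k_0$, and pass to an algebraically closed extension containing elements $u_1,u_2,\dots$ algebraically independent over $k_0$. Let $B_0$ be a component of $\Sigma_\alpha$. We may assume $\codim B_0\leq\lambda m$.

Break $B_0$ at the $u_i$, and stop at the first $j$ with $e_j\leq e^*$. This is possible since $\lambda m<\iota e^*$. By \eqref{gain}, $b_i\leq(\lambda m+D+1)/\iota\leq e^*/2$. Writing $e'=e_j$ and $h=h_j$, we get
\[b_i\leq e^*/2\leq e'\leq e^*.\]
Again by \eqref{gain}, the steps with $b_i>\beta$ lower the degree by at most $2\lambda m/\beta\leq e/4$ in total. Let $I=\{i:b_i\leq\beta\}$ and $J=\#I$. Then
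\[J\geq\frac e{4\beta}\geq\frac m{32\lambda d^2}=4de^*\geq4de'.\]

By Lemma \ref{closed}, $B_j\subset\Sigma_{\alpha h^d}$. We claim that $\alpha h^d$ is a generic point of $H_{de'}^\vee$ over $k_0$. It is the value at the generic point $(u_1,\dots,u_j)$ of the $k_0$-morphism
\[\A^j\to H_{de'}^\vee,\qquad(w_1,\dots,w_j)\mapsto\alpha\prod_i(t-w_i)^{db_i}.\]
So it suffices to show that the differential is onto at this point. If it is not, there is a nonzero $g\in H_{de'}$ with
\[db_i\,\alpha\big(h^dg/(t-u_i)\big)=0\qquad\text{for all }i.\]
For $i\in I$ we have $p\nmid db_i$. Put $h_I=\prod_{i\in I}(t-u_i)$ and $\alpha'=\alpha\cdot(h^d/h_I)\in H_{de'+J}^\vee$. The polynomials $h_I/(t-u_i)$, $i\in I$, span $H_{J-1}$. So $g$, viewed in $H_{de'+1}$, kills $\alpha'$, and $\deg\alpha'\leq de'+1$. On the other hand, Lemma \ref{degree}(2) with $c=de'$ gives
\[\deg\alpha'\geq\min\{m,J/2\}\geq2de'.\]
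As $m$ is large, we have $de'>1$, a contradiction. The claim follows.

Since $r\geq2^{16}K^2$, Proposition \ref{general} applies to $\alpha h^d$. Thus
\[\codim B_0\geq\codim B_j\geq Ke'-r^2\geq Ke^*/2-r^2=\lambda m-r^2.\qedhere\]
\end{proof}

\section{Estimates of exponential sums}\label{estimate}

From now on $k$ is finite, $p\nmid2d$, and $f$ is smooth on $X$. Critical loci and cohomology are taken over $\bar k$, and $\ell\neq p$. We use the following bound of Wan and Zhang \cite[\S1.1]{WZ}: a closed subset of $\A^N$ cut out by polynomials of degree $\leq\delta$ has total compactly supported $\ell$-adic Betti number at most $3(24\delta+12)^N$. The next proposition adapts Katz's estimate \cite{Ka} to the singular cone $A_e$.

\begin{prop}\label{cohomology}
There is a constant $C$, depending only on $X$ and $d$, such that
\[\Big|\sum_{x\in A_e(k)}\psi(f_\alpha(x))\Big|\leq C^{e+1}q^{(\dim A_e+\dim\Sigma_\alpha)/2+1}.\]
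\end{prop}

\begin{proof}
Put $N=\dim A_e$ and $N'=\dim\Sigma_\alpha$. Let $\bar A$ be the projectivization of the cone $A_e\times\A^1$, with coordinates $(x:w)$. Let $j:A_e\to\bar A$ be the chart $w=1$, and let $\mathcal K=j_!\mathbb Q_\ell[N]$. It lies in ${}^pD^{\leq0}$ for the perverse $t$-structure. Fix $c\in k$, and let $i:T\to\bar A$ be the zero scheme of $f_\alpha(x)-cw^d$. The localized first Chern class of this section of $\OO(d)$ defines a Gysin morphism
\[i^*\mathcal K(-1)[-2]\to i^!\mathcal K,\]
which commutes with smooth pullback. Let $\mathcal Q$ be its cone.

We first show that $\mathcal Q$ vanishes at $(x:w)$ if $x\notin\Sigma_\alpha$. We may work on $A_e\times\A^1-\{0\}$. Take $a$ as in Lemma \ref{flow}. The map $(s,y)\mapsto(s,a(s,y))$ is a morphism between flat $\A^1$-schemes, and is an open immersion over $s=0$. So it is \'etale along that fiber, and $a$ is smooth there. Pull back by $a\times\mathrm{id}$ to $\A^1\times B$, where $B=U\times\A^1$. The pullback of $\mathcal K$ comes from $B$. The morphism
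\[\A^1\times B\to\A^1\times B,\qquad(s,y,w)\mapsto\big(f_\alpha(a(s,y))-cw^d,y,w\big)\]
is \'etale at $(0,x,w)$. We are reduced to the inclusion $\{0\}\times B\subset\A^1\times B$ and a complex coming from $B$. There the Gysin morphism is an isomorphism by relative purity \cite[XVI, \S3]{SGA4}.

Thus the support of $\mathcal Q$ has dimension $\leq N'$. The complement of $T$ is affine, and direct image under an affine morphism preserves ${}^pD^{\leq0}$ \cite[4.1.1]{BBD}. Hence $i^!\mathcal K\in{}^pD^{\leq1}$. Also $i^*\mathcal K[-1]\in{}^pD^{\leq1}$. So $\mathcal Q\in{}^pD^{\leq1}$, and $H^b(T,\mathcal Q)=0$ for $b>N'+1$. The same theorem gives $H^b(\bar A-T,\mathcal K)=0$ for $b>0$, so that $H^b(T,i^!\mathcal K)\cong H^b(\bar A,\mathcal K)$ for $b\geq2$. We obtain Frobenius equivariant isomorphisms
\[H_c^{b-2}(f_\alpha^{-1}(c),\mathbb Q_\ell)(-1)\cong H_c^b(A_e,\mathbb Q_\ell)\qquad(b>N+N'+2).\]
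In the remaining degrees both sides have weights $\leq N+N'+2$, by \cite[3.3.1]{De}. Both varieties are cut out in $V\otimes H_e$ by equations of degree $\leq\max\{2,d\}$. The trace formula and the Betti bound give
\[\big|q\,\#f_\alpha^{-1}(c)(k)-\#A_e(k)\big|\leq C^{e+1}q^{(N+N')/2+1}.\]
Multiply the expression inside the absolute value by $\psi(c)/q$, and sum over $c\in k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
Let $S_e(\alpha)$ be the sum in Proposition \ref{cohomology}. By Theorem \ref{codim}, it satisfies the bound claimed for $\Hyp_e(\alpha)$. By M\"obius inversion over the divisor of zeros of $x$,
\[|\Hyp_e(\alpha)|\leq\sum_{b=0}^e\ \sum_{h\in\PP(H_b)(k)}|S_{e-b}(\alpha h^d)-1|.\]
There are at most $2q^b$ choices of $h$, and $\deg(\alpha h^d)\geq\deg\alpha-db$. So the right side is at most
\[2C^{e+1}q^{\iota e-\frac\lambda2\deg\alpha+C}\sum_{b\geq0}q^{(1-\iota+\lambda d/2)b}+4q^e.\]
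Since $\iota\geq\lambda d/2+2$ and $\deg\alpha\leq de/2+1$, the theorem follows after enlarging $C$.
\end{proof}

\section{Application: Manin's conjecture}\label{application}

In this section, implied constants and the constants $C$ depend only on $X$ and $d$. We use the following proposition, whose proof is given in Appendix \ref{appendix}. Put $\eta_0=1/(4D+8)$.

\begin{prop}\label{equi}
Suppose $q\geq16$ and $e\geq1$. Let $Z=\sum n_v[v]$ be an effective divisor of degree $m$ on $\PP^1$, viewed as a subscheme. Let $\Omega=\prod\Omega_v$ be a subset of $X(Z)=\prod X(n_v[v])$. Then
\[\#\{\varphi\in\Mor_e(X)(k):\varphi|_Z\in\Omega\}=c(X)q^{\iota e}\frac{\#\Omega}{\#X(Z)}+O\big(q^{(\iota-\eta_0)e+(D+1)(m+1)}\big).\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{manin}]
By orthogonality of characters,
\begin{equation}\label{circle}
(q-1)\,\#\Mor_e(Y)(k)=q^{-de-1}\sum_{\alpha\in H_{de}^\vee}\Hyp_e(\alpha).
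\end{equation}
Put $\eta=\eta_0/(8D+32)$ and $m_0=\lfloor4\eta e\rfloor$.

\emph{Minor arcs.} There are at most $2q^{2m}$ forms $\alpha$ of degree $m$. Theorem \ref{weyl} applies with $\lambda=5$, since $5^4<2^{10}$. Hence
\[\sum_{\deg\alpha>m_0}|\Hyp_e(\alpha)|\leq2C^{e+1}q^{\iota e+C}\sum_{m>m_0}q^{-m/2}=O\big(C^eq^{(\iota-2\eta)e+C}\big).\]
This is $O(q^{(\iota-\eta)e+C})$ once $q^\eta\geq C$.

\emph{Major arcs.} Suppose $\deg\alpha\leq m_0$. By Lemma \ref{degree}(1), there is an effective divisor $\cond\alpha$ of degree $\deg\alpha$ with the following property: the equation of a divisor $Z$ of degree $\leq m_0$ kills $\alpha$ if and only if $\cond\alpha\leq Z$. The forms killed by this equation are the linear forms on $H^0(Z,\OO(de))$. So for $\deg Z\leq m_0$,
\[\sum_{\cond\alpha\leq Z}\Hyp_e(\alpha)=(q-1)q^{\deg Z}\,\#\{\varphi\in\Mor_e(X)(k):\varphi|_Z\in Y(Z)\}.\]
Put $\tau_v=q_v\#Y(k_v)/\#X(k_v)$. As $X$ and $Y$ are smooth, we have $q^{\deg Z}\#Y(Z)/\#X(Z)=\prod_{v\in Z}\tau_v$. The M\"obius inverse of this function is $\prod_{v\in Z}(\tau_v-1)$ for reduced $Z$, and is zero otherwise. There are $O(q^{m_0})$ divisors of degree $\leq m_0$, each with at most $q^{m_0}$ subdivisors. Proposition \ref{equi} therefore gives
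\[\sum_{\deg\alpha\leq m_0}\Hyp_e(\alpha)=(q-1)c(X)q^{\iota e}\sum_{\substack{Z\text{ reduced}\\ \deg Z\leq m_0}}\prod_{v\in Z}(\tau_v-1)+O\big(q^{(\iota-\eta_0)e+(D+4)m_0+D+2}\big).\]
Note that $(D+4)m_0\leq\eta_0e/2$.

By the weak Lefschetz theorem, $H^{b-2}(Y)(-1)\cong H^b(X)$ for $b>D+1$. Together with \cite{De} and the Betti bound, this gives $\tau_v-1=O(q_v^{-(D-1)/2})$. So $|\tau_v-1|\leq q_v^{-3}$ for large $q$, and the sum over $Z$ equals $\prod_v\tau_v+O(q^{-m_0})$. The Bruhat decomposition gives $\#X(k_v)/q_v^D=1+q_v^{-1}+O(q_v^{-2})$, whence $c(X)=q^D(1+O(q^{-1}))$ and
\begin{equation}\label{constant}
c(Y)=q^{-1}c(X)\prod_v\tau_v=q^{D-1}(1+O(q^{-1})).
\end{equation}
Substituting both estimates in \eqref{circle} proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{irred}]
We argue as in \cite{BV}. The scheme $\Mor_e(Y)$ is the zero scheme of a section of a vector bundle of rank $de+1$ on the smooth scheme $\Mor_e(X)$. So all its components have dimension at least $N=(\iota-d)e+D-1$, and it is a local complete intersection if equality holds.

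Suppose the ground field is finite and $\eta e>C$. By Theorem \ref{manin} and \eqref{constant}, the number of points over an extension with $q$ elements is $(1+o(1))q^N$ as $q\to\infty$. By the Lang--Weil estimate, $\Mor_e(Y)$ has dimension $N$ and only one geometric component.

The forms $f$ which are smooth on $X$ are parametrized by a scheme of finite type over $\mathbb Z[1/(40d)!]$. The locus where $\Mor_e(Y)$ is geometrically irreducible of dimension $N$ is constructible and contains every closed point. So it is the whole scheme.
\end{proof}

\appendix
\section{Equidistribution of rational curves on $X$}\label{appendix}

We prove Proposition \ref{equi} by Poisson summation on the big cell, which is the method of Chambert-Loir and Tschinkel \cite{CLT}. We give the details because we need uniformity in $q$ and $Z$.

Let $F=k(t)$. Let $F_v$ be its completion at $v$, with ring of integers $\OO_v$ and uniformizer $\varpi_v$. For $M\in\mm(F_v)$, let $\delta_v(M)\geq0$ be the largest pole order of a coordinate of $\sigma(M)$. It depends only on $M$ modulo $\mm(\OO_v)$. The morphism $\PP^1\to X$ defined by $M\in\mm(F)$ has degree $\deg M=\sum_v\delta_v(M)\deg v$.

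\begin{lem}\label{local}
\begin{enumerate}
\item At most $4^jq_v^{(\iota-1)j}$ classes $M\in\mm(F_v)/\mm(\OO_v)$ have $\delta_v(M)=j$.
\item The classes with $\delta_v(M)=1$ are the $\varpi_v^{-1}\bar M$ with $\bar M\in\mm(k_v)$ of rank $\epsilon$. Their number is $q_v^{\iota-1}(1+O(q_v^{-1}))$. The sum of a nontrivial character of $\mm(k_v)$ over these $\bar M$ is $O(q_v^{\iota-3/2})$.
\end{enumerate}
\end{lem}

\begin{proof}
We drop the index $v$. By the Smith normal form, the image $Q$ of $M:\OO^r\to(F/\OO)^{n-r}$ has length $\epsilon\delta(M)$.

(1) In types A and C, $Q\cong\bigoplus\OO/\varpi^{l_i}$ for one of the at most $2^j$ partitions $(l_i)$ of $j$. Fix the partition. In type A, $M$ is a free $\mathrm{Aut}(Q)$-orbit of pairs consisting of a surjection $\OO^r\to Q$ and an injection $Q\to(F/\OO)^{n-r}$. There are at most $q^{nj}$ pairs, and $\#\mathrm{Aut}(Q)\geq(q/2)^j$. In type C, $M$ is a free orbit of pairs consisting of a surjection $\OO^r\to Q$ and a perfect symmetric $F/\OO$-valued form on $Q$. There are at most $\#\mathrm{Aut}(Q)$ such forms, hence at most $q^{rj}$ orbits.

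In type D, $Q$ carries a perfect alternating form. It is thus an orthogonal sum of hyperbolic planes over rings $\OO/\varpi^{l_i}$, for a partition $(l_i)$ of $j$. Its isometry group contains $\prod\mathrm{SL}_2(\OO/\varpi^{l_i})$, so has order $\geq(q^3/2)^j$. The class $M$ is a free orbit of this group on the at most $q^{2rj}$ surjections $\OO^r\to Q$. In all three types, each partition contributes at most $2^jq^{(\iota-1)j}$.

(2) The first assertion follows from the length of $Q$. In the three types, the matrices of rank $\epsilon$ are the nonzero values of $a\otimes b$, of $c\,a^2$ with $c\neq0$, and of $a\wedge b$. Each is taken $q-1$, $q-1$ and $q^3-q$ times respectively. This gives their number. The sum of the character over all $(a,b)$ is at most $q^{n-1}$ in type A and $q^{2r-2}$ in type D. In type C, the sum over $a$ for fixed $c$ is a Gauss sum of size at most $q^{r-1/2}$. Removing the parameters with value zero and dividing by the multiplicity gives the bound.
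\end{proof}

\begin{proof}[Proof of Proposition \ref{equi}]
We first count the morphisms which meet the big cell. For $v\in Z$, let $\chi_v$ be the characteristic function of the set of $M\in\mm(F_v)\subset X(\OO_v)$ whose reduction modulo $\varpi_v^{n_v}$ lies in $\Omega_v$. It is invariant under $\varpi_v^{n_v}\mm(\OO_v)$, since translations by $\mm$ extend to $X$. For $v\notin Z$ put $\chi_v=1$.

Give $\mm(\OO_v)$ volume $1$. Then $\mm(F)$ has covolume $q^{-D}$ in the adelic points of $\mm$, and the residue pairing identifies its annihilator with $\mm^\vee\otimes\Omega^1_F$. The adelic points of a given degree form a compact open set. Poisson summation, applied in each degree, gives an identity of power series in $z$:
\[\sum_{M\in\mm(F)}\prod_v\chi_v(M)\,(q^{-\iota}z)^{\deg M}=q^D\sum_{N\in\mm^\vee\otimes H^0(\Omega^1(Z))}\ \prod_vI_v(N,z),\]
\[I_v(N,z)=\int_{\mm(F_v)}\chi_v(M)(q^{-\iota}z)^{\delta_v(M)\deg v}\,\psi\big(\Tr_{k_v/k}\mathrm{res}_v\langle N,M\rangle\big)\,\dd M.\]
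There are at most $q^{Dm}$ values of $N$. Let $|z|\leq q^{1/4}$. By Lemma \ref{local}(1), the set $\delta_v=j$ contributes at most $(4q_v^{-3/4})^j\leq2^{-j}$ to $I_v$. In particular $|I_v|\leq2$.

Suppose $N\neq0$. Outside at most $2m$ places, we have $v\notin Z$ and $N$ does not vanish at $v$. There $I_v=1+O(q_v^{-5/4})$ by Lemma \ref{local}(2). So $\prod_vI_v$ is holomorphic and $O(q^m)$ on the disc, and its coefficient of $z^e$ is $O(q^{m-e/4})$.

Suppose $N=0$. For $v\notin Z$, Lemma \ref{local} gives $(1-(z/q)^{\deg v})I_v=1+O(q_v^{-3/2})$. Hence
\[\prod_vI_v(0,z)=\frac{\Psi(z)}{(1-z)(1-z/q)},\qquad\Psi(z)=\prod_v\big(1-(z/q)^{\deg v}\big)I_v(0,z),\]
where $\Psi$ is holomorphic and $O(q^m)$ on the disc. The coefficient of $z^e$ is $\Psi(1)/(1-q^{-1})+O(q^{m-e/4})$.

The invariant volume form of $\mm$ has a pole of order $\iota$ along the boundary $\partial X=\{y_0=0\}$. So $q_v^{-\iota\delta_v(M)}\dd M$ is the canonical measure on $X(\OO_v)$. It gives mass $q_v^{-lD}$ to each fiber of reduction modulo $\varpi_v^l$, for $l\geq1$. Therefore $I_v(0,1)=q_v^{-D}\#X(k_v)$ for $v\notin Z$, with the extra factor $\#\Omega_v/\#X(n_v[v])$ for $v\in Z$. The number of $\varphi$ which meet the big cell and satisfy $\varphi|_Z\in\Omega$ is thus
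\begin{equation}\label{cell}
c(X)q^{\iota e}\frac{\#\Omega}{\#X(Z)}+O\big(q^{\iota e-e/4+(D+1)m}\big).
\end{equation}

It remains to bound the number of morphisms with image in $\partial X$. Each meets one of the Weyl group translates of the big cell, and \eqref{cell} holds for these translates too. Apply it with $Z$ a closed point $v$ of degree $l=\lceil\eta_0e\rceil$, and with $\Omega=\partial X(k_v)$. We have $\#\Omega/\#X(Z)=O(q^{-l})$ and $c(X)=O(q^D)$. So the number of these morphisms is
\[O\big(q^{\iota e+D-l}+q^{\iota e-e/4+(D+1)l}\big)=O\big(q^{(\iota-\eta_0)e+D+1}\big).\qedhere\]
\end{proof}

\begin{thebibliography}{SGA4}
\bibitem[AS]{AS} A. Adolphson and S. Sperber, \emph{Exponential sums and Newton polyhedra: cohomology and estimates}, Ann. of Math. \textbf{130} (1989).
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).
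\bibitem[BKT]{BKT} A. Buch, A. Kresch and H. Tamvakis, \emph{Gromov--Witten invariants on Grassmannians}, J. Amer. Math. Soc. \textbf{16} (2003).
\bibitem[BV]{BV} T. Browning and P. Vishe, \emph{Rational curves on smooth hypersurfaces of low degree}, Algebra Number Theory \textbf{11} (2017).
\bibitem[CLT]{CLT} A. Chambert-Loir and Y. Tschinkel, \emph{On the distribution of points of bounded height on equivariant compactifications of vector groups}, Invent. Math. \textbf{148} (2002).
\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980).
\bibitem[DL]{DL} J. Denef and F. Loeser, \emph{Weights of exponential sums, intersection cohomology, and Newton polyhedra}, Invent. Math. \textbf{106} (1991).
\bibitem[Fi]{Fi} R. Findley, \emph{Rational curves in low degree hypersurfaces of Grassmannian varieties}, Ph.D. thesis, Stony Brook University, 2010.
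\bibitem[FL]{FL} L. Fu and X. Li, \emph{Hypergeometric $\ell$-adic sheaves for reductive groups}, arXiv:2411.11215v3.
\bibitem[FLL]{FLL} L. Fu, X. Li and C. Liu, \emph{Arithmetic hypergeometric $\mathcal D$-modules and exponential sums on reductive groups}, arXiv:2608.00470.
\bibitem[FMT]{FMT} J. Franke, Y. Manin and Y. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. \textbf{95} (1989).
\bibitem[HL]{HL} M. Hase-Liu, \emph{Birch's theorem over function fields with quadratically many variables}, arXiv:2608.27285.
\bibitem[Ka]{Ka} N. Katz, \emph{Estimates for ``singular'' exponential sums}, Int. Math. Res. Not. (1999), no. 16.
\bibitem[Lee]{Lee} S. A. Lee, \emph{Birch's theorem in function fields}, arXiv:1109.4953.
\bibitem[LL]{LL} X. Li and C. Liu, \emph{$p$-adic hypergeometric $\mathcal D^\dagger(\infty)$-module and exponential sums on reductive groups}, arXiv preprint, December 2025.
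\bibitem[Mo]{Mo} S. Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. \textbf{110} (1979).
\bibitem[Pe]{Pe} E. Peyre, \emph{Points de hauteur born\'ee sur les vari\'et\'es de drapeaux en caract\'eristique finie}, Acta Arith. \textbf{152} (2012).
\bibitem[Sa]{Sa} W. Sawin, \emph{The asymptotic in Waring's problem over function fields via a singular locus in the circle method}, arXiv:2412.14053.
\bibitem[SGA4]{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Tome 3, Lecture Notes in Math. \textbf{305}, Springer, 1973.
\bibitem[WZ]{WZ} D. Wan and D. Zhang, \emph{Betti number bounds for varieties and exponential sums}, arXiv:2501.12623.
\end{thebibliography}

\end{document}
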